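\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PSPACE}{\textsf{PSPACE}}
\newcommand{\sel}{[\mathrm{sel}]}
\newcommand{\nxt}{\mathrm{next}}
\newcommand{\tags}{\mathcal{R}}
\newcommand{\cands}{\mathcal{W}}

\title{The Power and Limits of Constant Space in Resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every CNF formula with a constant-space refutation in resolution
or polynomial calculus, however long, has a tree-like resolution refutation in
polylogarithmic space and quasi-polynomial length. Some increase in space is
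unavoidable. There are 4-CNF formulas of size $N$, refutable in clause space~6,
that require length $2^{N^{1-\varepsilon}}$ in space up to $\Omega(\log N)$, and
for any constant space bound the lower bound can be made $2^{\Omega(N)}$. Hence
constant space and polynomial length cannot always be achieved together, which
answers a question in [Nordstr\"om~'13]. Proof search has the same threshold.
Deciding whether clause space~6 suffices is \PSPACE-complete, and it is
\PSPACE-hard to tell space~6 from logarithmic space, whereas space~6 can be told
from large enough polylogarithmic space in quasi-polynomial time.
\end{abstract}

\section{Introduction}

Proof complexity measures the resources needed to certify that a formula in
conjunctive normal form (CNF) is unsatisfiable. The two resources closest to
computation are the length of a proof and the memory needed to check it. For
resolution they model the running time and memory of SAT solvers. This paper is
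about formulas whose proofs need almost no memory at all.

\subsection{Resolution Length, Width, and Space}

The \emph{length} of a resolution refutation is its number of clauses, and its
\emph{width} is the size of its largest clause. Its \emph{(clause) space},
introduced by Esteban and Tor\'an~\cite{ET01}, is the number of clauses that have
to be stored at the same time. Alekhnovich et al.~\cite{ABRW02} defined the
analogous \emph{monomial space} for the stronger system polynomial calculus
resolution (PCR). An unsatisfiable formula over $n$ variables always has a
refutation of depth at most $n$, space at most $n+2$ and length less than
$2^{n+1}$.

Small space is known to imply small width. For $k$-CNF formulas, clause space $s$
implies width $s+O(k)$~\cite{AD08}, and monomial space $s$ implies resolution
width $O(s^2+k)$~\cite{GKT19}. A formula of bounded width that is refutable in
constant space therefore has a refutation of polynomial length. The conversion
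gives no control over space, however, and there are formulas refutable in
constant width that need space $\Omega(n/\log n)$~\cite{BN08}.

The simplest source of space-efficient proofs is \emph{tree-like} resolution,
which corresponds to DPLL search and turns length $\tau$ into space
$O(\log\tau)$~\cite{ET01}. How far small-space proofs can go beyond tree-like ones
has been unclear. The published separations between general and tree-like space
are by a logarithmic factor~\cite{JMNZ12,TW21}; see also~\cite{JT26}.
Papamakarios and Razborov~\cite{PR23} proved that the logarithm of tree-like
length is polynomially bounded in terms of $\log n$, the space of any resolution
or PCR refutation, and the logarithm of the length of that refutation. A
refutation in constant space might have length $2^{\Theta(n)}$, and then this
bound is trivial.

\subsection{Resolution Trade-offs}

Ben-Sasson~\cite{Ben09} showed that space and width cannot be optimized together.
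Berkholz and Nordstr\"om~\cite{BN16}, building on Razborov~\cite{Raz16}, showed
that restricting width can even push space far above the worst-case bound $n+2$,
and they named such trade-offs \emph{supercritical}. Trade-offs of this kind are
also known between length and space~\cite{BBI16}, between length and
depth~\cite{dRFJNP25,GMRS25}, and between variable space and length~\cite{Raz18}.

Much less is known at the low end of the space scale. Ben-Sasson and
Nordstr\"om~\cite{BN11} obtained superpolynomial length-space trade-offs for
arbitrarily slowly growing space bounds, but only polynomial ones for constant
space. This limit is inherent in their use of pebbling, since a constant number
of pebbles has only polynomially many placements. The survey~\cite{Nor13} asks
whether a formula refutable in constant space can always be refuted in constant
space and polynomial length simultaneously.

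A related question is how hard it is to recognize formulas of constant space.
Width is \textsf{EXPTIME}-complete~\cite{Ber12} and tree-like space is
\PSPACE-complete~\cite{HU07} when the bound is part of the input, but both can be
decided in polynomial time for every fixed bound.

\subsection{Our Contribution}

Our first result is a speed-up theorem. It makes no assumption on the length of
the given proof or on the width of the formula. Logarithms are to base~2.

\begin{theorem}\label{thm:speedup}
Let $F$ be a CNF formula over $n$ variables that has a resolution refutation in
clause space $s$, or a PCR refutation over any field in monomial space $s$. Set
\[
  D=\lceil\log(2n+2)\rceil \qquad\text{and}\qquad R=3s^2D\binom{s+D}{s}.
\]
Then $F$ has a tree-like resolution refutation in space at most $R+2$ and length
at most $2(n+1)^R$.
\end{theorem}

For constant $s$ we have $R=O(\log^{s+1}n)$. So constant-space proofs, even
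algebraic ones, are never more than quasi-polynomially ahead of DPLL, and
constant monomial space implies polylogarithmic clause space. For $s=o(\log n)$
we have $R=n^{o(1)}$. In particular, every family of formulas with tree-like
length $2^{n^{\Omega(1)}}$ needs monomial space $\Omega(\log n)$ over every field.

Our second result shows that no such speed-up is possible if the space is to stay
constant, or even below a small multiple of $\log n$. The \emph{size} of a formula
is its total number of literals.

\begin{theorem}\label{thm:tradeoff}
For each of the following two statements there is an explicit infinite family of
4-CNF formulas satisfying it, in which a formula of size $N$ has one resolution
refutation in space $6$ and another in length $O(N)$ and width $O(1)$.
\begin{enumerate}
\item[(a)] For a given constant $s$, every resolution or PCR refutation in space
  $s$ has length $2^{\Omega(N)}$.
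\item[(b)] For a given $\varepsilon\in(0,1)$ and some $c=c(\varepsilon)>0$, every
  resolution or PCR refutation in space $c\log N$ has length at least
  $2^{N^{1-\varepsilon}}$.
\end{enumerate}
For resolution, the same lower bounds hold for depth.
\end{theorem}

Part~(a) answers the question in~\cite{Nor13} negatively. It is optimal up to the
constant in the exponent, because there are only $2^{O(sn)}$ sets of $s$ clauses.
The statement about depth is supercritical by an exponential margin, even in
terms of formula size. By Theorem~\ref{thm:speedup}, the range of space in
part~(b) is optimal up to the power of the logarithm. In space $O(\log^7N)$ the
length drops to quasi-polynomial.

The same threshold appears in the complexity of finding proofs.

\begin{theorem}\label{thm:complexity}
\begin{enumerate}
\item[(a)] There is a $c>0$ such that it is \PSPACE-hard to distinguish 4-CNF
  formulas of size $N$ that have a resolution refutation in space $6$ from those
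  that have no resolution or PCR refutation in space $c\log N$. For every fixed
  $s\ge6$, deciding whether a 4-CNF formula has a resolution refutation in space
  $s$ is \PSPACE-complete.
\item[(b)] For every fixed $s$ there is an algorithm that, given a CNF formula of
  size $N$ with a resolution or PCR refutation in space $s$, finds a resolution
  refutation in space $O(\log^{s+1}N)$ in time $2^{O(\log^{s+2}N)}$.
\end{enumerate}
\end{theorem}

The point of part~(a) is that the space bound is fixed. Hardness at a fixed bound
cannot come from width lower bounds, since constant width is decidable in
polynomial time. By part~(b), the gap in~(a) cannot be widened to
$\omega(\log^7N)$ unless \PSPACE\ has quasi-polynomial-time algorithms.

\subsection{Techniques}

For the speed-up we view a refutation as a sequence of memory configurations that
starts out true and ends up false, and we search for a step where the truth value
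changes. The search is a decision tree in which only the answer ``false'' is
charged. Binary search, as in~\cite{PR23}, costs too much when the sequence is
exponentially long. Like Galesi et al.~\cite{GKT19}, we instead shrink an
interval between a true and a false configuration by induction on the number of
monomials. The new ingredient is that we halve the number of \emph{literals} that
matter in the interval, rather than its length. A few false literals cut the
interval into pieces, and a recursive call with one monomial fewer selects a
piece. There may be exponentially many pieces, but the one selected always has a
short description. We can therefore choose the false literals in advance, by a
greedy hitting set argument, so that every piece with a short description has few
literals.

For the lower bounds we use substitution, as in~\cite{BN08,BN11,BN16}, but we let
a whole block of variables share one selector bit. Two wide clauses can then
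store any subset of a block, and six clauses suffice to pass this subset on to
another block while applying a monotone circuit to it. In this way constant space
can run any polynomial-space computation. With slightly more space a proof could
cheat by merging the states of different time steps. We prevent this by nesting
the construction so that cheating costs one more block at each level. To pass
from monomials to blocks we adapt the locality lemma of~\cite{ABRW02,BG15}, making
the set of relevant blocks independent of the truth values. The resulting
combinatorial problem is a block version of Dalmau's pebble-relation
game~\cite{Dal05}.

\subsection{Organization of This Paper}

Section~\ref{sec:prelims} fixes definitions. Section~\ref{sec:main} derives the
three theorems from a speed-up lemma and a simulation lemma. The first is proved
in Section~\ref{sec:speedup}, and the second in Sections~\ref{sec:selectors}
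and~\ref{sec:simulation}. Section~\ref{sec:conclusion} lists open problems, and
Appendix~\ref{app:standard} contains the proofs of two standard facts.

\section{Preliminaries}\label{sec:prelims}

A \emph{literal} is a variable or its negation. A \emph{clause} is a disjunction
of literals over distinct variables, and a \emph{term} is a conjunction of
literals. The clauses of a CNF formula $F$ are its \emph{axioms}.

A \emph{resolution refutation} of $F$ is a sequence of sets of clauses that
begins with the empty set and ends with a set containing the empty clause. Each
step downloads an axiom, erases a clause, or adds a clause inferred from stored
ones. An inference is either a resolution step, deriving $B\lor C$ from $B\lor x$
and $C\lor\overline x$, or a weakening. The \emph{length} is the number of
downloads and inferences, and the \emph{space} is the size of the largest set.
Thus a resolution step needs room for both premises and the conclusion. The
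downloads and inferences form a directed acyclic graph. The \emph{depth} is the
length of a longest path in it, and the refutation is \emph{tree-like} if the
graph is a tree.

A \emph{PCR refutation}~\cite{ABRW02} stores polynomials over a field, with
separate formal variables for $x$ and $\overline x$. Its space is the largest
number of distinct monomials stored at one time. We use only that its rules are
sound for Boolean assignments and that each monomial evaluates like a term. The
following definition covers both systems.

\begin{definition}
A \emph{configuration} of space $s$ is a list of at most $s$ terms together with
a Boolean function of their truth values. A \emph{term refutation} of $F$ in
space $s$ and length $\tau$ is a sequence $M_0,\dots,M_\tau$ of such
configurations in which $M_0$ is identically true, $M_\tau$ is identically false,
and for each $t\in[\tau]$ there is an axiom $A_t\in F$ such that
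$M_{t-1}\land A_t$ implies $M_t$.
\end{definition}

\begin{observation}\label{obs:term}
A resolution or PCR refutation of $F$ in space $s$ that downloads clauses of $F$
a total of $\tau$ times yields a term refutation in space $s$ and length $\tau$.
\end{observation}

To see this, let $M_t$ for $0<t<\tau$ say that everything stored just before
download number $t+1$ holds. A clause is the negation of a term, and a polynomial
equation is a Boolean function of the values of its monomials.

A \emph{decision tree} for $F$ asks at each inner node for the value of a literal
that is not yet assigned. At each leaf the answers must falsify an axiom. The
\emph{cost} of the tree is the largest number of answers ``false'' on any path.
This is the measure of the Prover--Delayer game~\cite{PI00,ET03}. The next two
observations are standard (see~\cite{ET01,Kul99} for the first, and
compare~\cite{PR23} for the second), and we prove them in the appendix.

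\begin{observation}\label{obs:tree}
If a formula of size $N$ over $n$ variables has a decision tree of cost $R$, then
it has a tree-like resolution refutation in space at most $R+2$ and length at
most $2(n+1)^R$. Given $R$, such a refutation can be found in time $N^{O(R+1)}$.
\end{observation}

\begin{observation}\label{obs:depth}
If a formula has a resolution refutation in space $s$ and depth $d$, then it has
one in space $s$ and length at most $(d+1)^s$.
\end{observation}

\section{Proof of Main Theorems}\label{sec:main}

We first state the two lemmas that do the work.

\begin{lemma}[Speed-up lemma]\label{lem:speedup}
If a formula over $n$ variables has a term refutation in space $s\ge1$, then it
has a decision tree of cost at most $3s^2D\binom{s+D}{s}$, where
$D=\lceil\log(2n+2)\rceil$.
\end{lemma}

A \emph{monotone system} consists of a circuit $\Phi$ with $k$ inputs and $k$
outputs, a start set $X_0\subseteq[k]$, and a target $z\in[k]$. The circuit has
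binary AND and OR gates and no constants. Its inputs and gates are called
\emph{wires}, and their number is the \emph{size} of the system. We identify bit
vectors with subsets of $[k]$, so that $\Phi(\emptyset)=\emptyset$, and we put
$X_{j+1}=\Phi(X_j)$. The \emph{hitting time} is the least $j$ with $z\in X_j$, or
$\infty$ if there is no such $j$.

Any Boolean circuit with equally many inputs and outputs can be iterated by a
monotone system whose size is larger by only a constant factor. One represents
each bit by two wires, carrying the bit and its negation.

\begin{lemma}[Simulation lemma]\label{lem:simulation}
Given a monotone system of size $m$ and an integer $L\ge1$, one can construct in
time polynomial in $m$ and $2^L$ a 4-CNF formula $F$ of size $N$, where
$m\le N=O(16^LLm)$, with the following properties. Let $T$ be the hitting time of
the system.
\begin{enumerate}
\item If $T<\infty$, then $F$ has a resolution refutation in space $6$, and
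  another in length $O(N)$ and width $O(1)$.
\item If $8s+2\le L$, then every term refutation of $F$ in space $s$ has length
  greater than $T$. In particular, if $T=\infty$ there is no such refutation.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:speedup}]
Combine Observation~\ref{obs:term}, Lemma~\ref{lem:speedup} and
Observation~\ref{obs:tree}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Take the monotone system that increments an $\ell$-bit counter starting from
zero, with the most significant bit as target. It has size $\Theta(\ell)$ and
hitting time $T=2^{\ell-1}$. Apply Lemma~\ref{lem:simulation}. The upper bounds
are given by the lemma. By Observations~\ref{obs:term} and~\ref{obs:depth}, every
refutation in space $s\le(L-2)/8$ has length greater than $T$ and, in resolution,
depth at least $T^{1/s}-1$.

For~(a) choose $L=8s+2$. Then $N=\Theta(\ell)$, and both bounds are
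$2^{\Omega(N)}$.

For~(b) choose $L=\lfloor(\varepsilon/5)\log\ell\rfloor$. For large $\ell$ we have
$\ell\le N\le\ell^{1+\varepsilon}$, and $(L-2)/8\ge c\log N$ for some
$c=c(\varepsilon)>0$. Both bounds are then $2^{\Omega(\ell/\log\ell)}$. This
exceeds $2^{N^{1-\varepsilon}}$ for large $\ell$, since
$N^{1-\varepsilon}\le\ell^{1-\varepsilon^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complexity}]
Fix a deterministic polynomial-space machine for a language in \PSPACE. For a
given input, encode its configurations as bit strings of a fixed polynomial
length, with one bit indicating acceptance. The successor function has a circuit
that can be built in polynomial time. This gives a monotone system whose hitting
time is finite if and only if the input is accepted. By padding we may assume
that its size $m$ exceeds any desired constant.

Apply Lemma~\ref{lem:simulation} with $L=\lceil\log m\rceil$. Then
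$m\le N\le m^6$ for large $m$, so $(L-2)/8\ge c\log N$ for an absolute constant
$c>0$. Accepted inputs give formulas refutable in space $6$. Rejected inputs give
formulas with no refutation in space $c\log N$. For fixed $s\ge6$ we can ensure
$c\log N\ge s$, so deciding space $s$ is \PSPACE-hard. The problem is in \PSPACE\
by Savitch's theorem, since a refutation can be guessed one step at a time.

Part~(b) follows from Observation~\ref{obs:term}, Lemma~\ref{lem:speedup} and the
algorithm in Observation~\ref{obs:tree}.
\end{proof}

\section{Speeding Up Small-Space Proofs}\label{sec:speedup}

In this section we prove Lemma~\ref{lem:speedup}. Fix a term refutation
$M_0,\dots,M_\tau$ in space $s$. We describe the decision tree as a procedure
that asks queries, and write $\alpha$ for the partial assignment given by the
answers so far. A literal is called \emph{true} or \emph{false} if $\alpha$ makes
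it so.

A pair of times $a<b$ is a \emph{window} if every total extension of $\alpha$
satisfies $M_a$ and falsifies $M_b$. A window remains a window when $\alpha$
grows. Initially $(0,\tau)$ is a window. If $(t-1,t)$ is a window, then every
extension of $\alpha$ falsifies $A_t$, and the tree can stop. A time $t$ is
\emph{inside} a pair $(a,b)$ if $a<t<b$.

The next two definitions depend only on the refutation, and not on $\alpha$.

\begin{definition}[Tags]
A \emph{tag} is a sequence $\rho$ of at most $s$ literals. A term is \emph{live}
for $\rho$ if it contains no literal of $\rho$. Every time matches the empty tag.
A time $t$ \emph{matches} the tag $\rho\lambda$, obtained by appending the literal
$\lambda$ to $\rho$, if $t$ matches $\rho$ and $\lambda$ occurs in a term of $M_t$
that is live for $\rho$. The \emph{default value} of $t$ for $\rho$ is the value
of $M_t$ when the terms live for $\rho$ are given the value $1$ and all other
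terms the value~$0$.
\end{definition}

If $t$ matches a tag of length $s-r$, then at most $r$ terms of $M_t$ are live for
that tag.

\begin{definition}[Moves]
A \emph{move} is specified by $\rho$ and $\rho'$, each of which is a tag or a
blank that no time matches. It takes a pair $(a,b)$ to the pair $(a',b')$ defined
as follows.
\begin{itemize}
\item $a'$ is the last time inside $(a,b)$ that matches $\rho$ and has default
  value $1$ for $\rho$. If there is none, $a'=a$.
\item $b'$ is the first time inside $(a',b)$ that matches $\rho'$. If there is
  none, $b'=b$.
\end{itemize}
\end{definition}

There are at most $(2n+1)^s+1\le2^{sD}$ choices for each of $\rho$ and $\rho'$,
and two blanks leave the pair unchanged. Hence, from any pair,
\begin{equation}\label{eq:count}
  \text{at most $2^{2sD\kappa}$ pairs can be reached by at most $\kappa$ moves.}
\end{equation}
Note that this bound does not involve $\tau$.

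Let $\tags$ be a set of tags and $W$ a pair of times. An \emph{$\tags$-entry} in
$W$ is a pair $(t,\rho)$ such that $\rho\in\tags$ and $t$ is a time inside $W$ that
matches $\rho$. A literal is \emph{pending} if it is not true and, for some
$\tags$-entry $(t,\rho)$ in $W$, it occurs in a term of $M_t$ that is live for
$\rho$. We write $V(\tags,W)$ for the set of pending literals. It may contain
false literals. It can only shrink when $\alpha$ grows or $W$ is replaced by a
subinterval.

\begin{lemma}[Main technical lemma]\label{lem:technical}
Let $0\le r\le s$ and $d\ge0$. Let $W$ be a window, and let $\tags$ be a set of
tags of length $s-r$ all of whose literals are false. Suppose that
$|V(\tags,W)|<2^d$. Then there is a query procedure that receives at most
$3sDr\binom{r+d}{r}$ answers ``false'' and returns a window $W'$ such that
\begin{enumerate}
\item there is no $\tags$-entry in $W'$, and
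\item $W'$ can be reached from $W$ by at most $\binom{r+d}{r}$ moves.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $r+d$.

Suppose first that $r=0$ or $d=0$. In both cases no literal is pending. So for
every $\tags$-entry $(t,\rho)$ in $W=(a,b)$, the terms of $M_t$ that are live for
$\rho$ are satisfied by $\alpha$. The other terms contain a literal of $\rho$ and
are falsified by $\alpha$. Thus $\alpha$ fixes $M_t$ to its default value for
$\rho$.

Let $a'$ be the last time of an entry with default value $1$, or $a$ if there is
none. Let $b'$ be the first time of an entry after $a'$, or $b$ if there is none.
An entry at time $b'$ has default value $0$ by the choice of $a'$. Hence
$(a',b')$ is a window, and it contains no entry. It is obtained from $W$ by one
move, namely the one given by the tags of the two chosen entries, with a blank
wherever no entry was chosen. No query has been made.

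Now let $r,d\ge1$, and put $\kappa=\binom{r-1+d}{r-1}$. The procedure has three
steps.

\smallskip\noindent\emph{Step 1: choosing false literals.}
Let $\cands$ be the set of all pairs that can be reached from $W$ by at most
$\kappa$ moves. We build a set $G$ of false literals, which is initially empty.
Call $U\in\cands$ \emph{open} if, for the current $\alpha$ and $G$,
\[
  V(\tags,U)\cap G=\emptyset \qquad\text{and}\qquad |V(\tags,U)|\ge2^{d-1}.
\]
Each $V(\tags,U)$ is a subset of $V(\tags,W)$, which has fewer than $2^d$
elements. So as long as there are open pairs, some literal $\lambda$ lies in
$V(\tags,U)$ for at least half of the open pairs $U$. Query $\lambda$ unless it is
already false. If it is false, add it to $G$. Repeat until no pair is open.

This process ends, since each round either makes a pending literal true or adds a
new one to $G$. A pair that has stopped being open never becomes open again,
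because false literals stay pending. Each addition to $G$ closes at least half of
the open pairs. By~\eqref{eq:count}, the number of answers ``false'' in this step
is at most
\[
  |G|\le\log|\cands|+1\le2sD\kappa+1\le3sD\kappa .
\]

\smallskip\noindent\emph{Step 2: recursing with one term fewer.}
Let $\tags'=\{\rho\lambda:\rho\in\tags,\ \lambda\in G\}$. These tags have length
$s-(r-1)$ and consist of false literals. A time that matches $\rho\lambda$ also
matches $\rho$, and a term that is live for $\rho\lambda$ is also live for $\rho$.
Hence $V(\tags',W)\subseteq V(\tags,W)$, and we can apply the induction hypothesis
to $\tags'$ and $W$ with parameters $(r-1,d)$. It returns a window $U\in\cands$
with no $\tags'$-entry.

If some $\lambda\in G$ belonged to $V(\tags,U)$, then $\lambda$ would occur in a
term live for $\rho$ at some $\tags$-entry $(t,\rho)$ in $U$. Then
$(t,\rho\lambda)$ would be an $\tags'$-entry in $U$, which is impossible. So
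$V(\tags,U)\cap G=\emptyset$. Since $U$ is not open, we conclude that
$|V(\tags,U)|<2^{d-1}$.

\smallskip\noindent\emph{Step 3: recursing with half as many literals.}
Apply the induction hypothesis to $\tags$ and $U$ with parameters $(r,d-1)$, and
return the resulting window $W'$. It contains no $\tags$-entry.

\smallskip
The number of moves from $W$ to $W'$ is at most
$\kappa+\binom{r+d-1}{r}=\binom{r+d}{r}$. The number of answers ``false'' in the
three steps is at most
\[
  3sD\kappa+3sD(r-1)\kappa+3sDr\binom{r+d-1}{r}=3sDr\binom{r+d}{r}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:speedup}]
Apply Lemma~\ref{lem:technical} to the window $(0,\tau)$ with $r=s$ and $d=D$,
letting $\tags$ consist of the empty tag. There are only $2n<2^D$ literals, so the
hypothesis holds. Every time matches the empty tag, so the window returned has no
time inside it. It is therefore of the form $(t-1,t)$, and the answers falsify
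$A_t$.
\end{proof}

\section{Substitution with Shared Selectors}\label{sec:selectors}

We now turn to the simulation lemma. Throughout this section, $H$ is a CNF
formula whose variables are partitioned into \emph{blocks} in such a way that
every clause mentions at most two blocks.

\begin{definition}
The formula $H\sel$ has a \emph{selector} variable $y_p$ for each block $p$, and
two variables $x^0,x^1$ for each variable $x$ of $H$. We regard $y_p$ and all
$x^0,x^1$ with $x\in p$ as belonging to block $p$. An assignment $\alpha$ to these
variables \emph{encodes} the assignment that gives each $x\in p$ the value
$\alpha(x^{\alpha(y_p)})$.

Write $[y_p\ne b]$ for the literal that is false exactly when $y_p=b$. For each
clause $C\in H$ and each choice of a bit $b_p$ for every block $p$ mentioned in
$C$, the formula $H\sel$ contains the clause obtained by replacing each $x\in p$
with $x^{b_p}$ and adding the literals $[y_p\ne b_p]$.
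\end{definition}

An assignment satisfies all clauses arising from $C$ if and only if it encodes an
assignment satisfying $C$. We also need the following flexibility.

\begin{observation}\label{obs:flexible}
For every assignment to a block of $H$ and every literal $\lambda$ of the
corresponding block of $H\sel$, some encoding of the assignment falsifies
$\lambda$.
\end{observation}

Indeed, if $\lambda$ is over the selector, we set the selector as required and
write the assignment into the selected copy. If $\lambda$ is over $x^b$, we select
copy $1-b$, which leaves $x^b$ free.

\subsection{Carrying a Block in Six Clauses}

Suppose that $H$ is a Horn formula. A \emph{position} is a pair $(p,X)$, where $X$
is a set of variables of block $p$. There is a \emph{step} from $(p,X)$ to $(q,Y)$
if every variable in $Y$ can be obtained from $X$ by forward chaining, using only
clauses of $H$ that mention no blocks other than $p$ and $q$. We allow $p=q$.

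\begin{lemma}\label{lem:six}
If a sequence of steps leads from a position $(p,\emptyset)$ to a position
$(q,\{x\})$ such that $\overline x$ is a clause of $H$, then $H\sel$ has a
resolution refutation in space $6$.
\end{lemma}

\begin{proof}
Represent a position $(p,X)$ by the two clauses
\[
  K_b(p,X)=[y_p\ne b]\lor\bigvee_{x\in X}\overline{x^b},\qquad b\in\{0,1\}.
\]
For the last position these are axioms. For the first position they are $y_p$ and
$\overline{y_p}$, which resolve to the empty clause. So it suffices to traverse one
step from $(p,X)$ to $(q,Y)$ backwards in space $6$.

Fix bits $a$ and $b$, equal if $p=q$, for the selectors of $p$ and $q$. Start from
$K_b(q,Y)$ and go through the variables obtained by forward chaining in reverse
order. If the current clause contains the negation of the selected copy of such a
variable, resolve it with the axiom arising, for the bits $a$ and $b$, from the
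clause that produced the variable. After a final weakening we have
\[
  E_{a,b}=K_a(p,X)\lor[y_q\ne b].
\]
This derivation uses three slots, for the current clause, an axiom and the
resolvent.

If $p=q$, then $E_{a,a}=K_a(p,X)$ and we are done. Otherwise, keep $K_0(q,Y)$ and
$K_1(q,Y)$ while deriving first $E_{0,0}$ and then $E_{0,1}$. This takes at most
$2+1+3=6$ slots. Resolve these two clauses to get $K_0(p,X)$, and erase them. Then
derive $E_{1,0}$ and $E_{1,1}$, this time letting $K_b(q,Y)$ itself be the current
clause, which takes at most $5$ slots. Resolve them to get $K_1(p,X)$.
\end{proof}

\subsection{From Terms to Blocks}

\begin{definition}
A \emph{schedule} of width $w$ and length $\tau$ is a sequence $P_1,\dots,P_\tau$
of sets of at most $w$ blocks each. A \emph{solution} of the schedule is a
sequence $\xi_1,\dots,\xi_\tau$ of assignments to the variables of $H$ such that
\begin{itemize}
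\item $\xi_t$ satisfies every clause of $H$ that mentions only blocks in $P_t$,
  and
\item $\xi_t$ and $\xi_{t+1}$ agree on the blocks in $P_t\cap P_{t+1}$.
\end{itemize}
\end{definition}

A solution may depend on the whole schedule, including its future. This is why
the next lemma is useful even for formulas refutable in constant width.

\begin{lemma}\label{lem:lifting}
If $H\sel$ has a term refutation in space $s$ and length $\tau$, then some
schedule of width $8s+2$ and length $\tau$ has no solution.
\end{lemma}

\begin{proof}
A \emph{frame} is a set of two-literal clauses over the variables of $H\sel$ in
which each clause joins two different blocks and no block is mentioned by two
clauses. Its \emph{components} are the pairs of blocks joined by a clause and the
remaining single blocks. Observation~\ref{obs:flexible} gives the following
property.
\begin{itemize}
\item[$(\ast)$] For every assignment $\xi$ to the variables of $H$, every component
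  and every literal $\lambda$ in that component, some encoding of $\xi$ on the
  component falsifies $\lambda$ and satisfies the clause of the component, if it
  has one.
\end{itemize}
For a pair of blocks, one satisfies the clause in the block that does not contain
$\lambda$. In particular, every $\xi$ has an encoding that satisfies the whole
frame.

Say that an assignment $\xi$ and a frame $\Gamma$ \emph{secure} a configuration $M$
if every encoding of $\xi$ that satisfies $\Gamma$ also satisfies $M$.

\begin{claim}\label{claim:locality}
For every frame $\Gamma$ and every configuration $M$ of space $s$, there are a
frame $\Gamma'$ and a set $B$ of at most $4s$ blocks with the following property.
Whenever $\xi$ and $\Gamma$ secure $M$, and $\xi'$ agrees with $\xi$ on $B$, then
$\xi'$ and $\Gamma'$ secure $M$.
\end{claim}

We first show how the claim gives the lemma. Let $M_0,\dots,M_\tau$ be the
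refutation, and let $C_t\in H$ be a clause from which the axiom $A_t$ arises. Put
$\Gamma_0=\emptyset$ and $B_0=\emptyset$. Obtain $\Gamma_t$ and $B_t$ by applying
the claim to $\Gamma_{t-1}$ and $M_t$. Let $P_t$ consist of $B_{t-1}$, $B_t$ and
the blocks mentioned in $C_t$. This is a schedule of width $8s+2$.

Suppose that it has a solution $\xi_1,\dots,\xi_\tau$. We show by induction on $t$
that $\xi_t$ and $\Gamma_{t-1}$ secure $M_t$. They secure $M_{t-1}$. For $t=1$ this
is trivial. For $t>1$ it follows from the induction hypothesis and the claim,
since $B_{t-1}\subseteq P_{t-1}\cap P_t$. Moreover, $\xi_t$ satisfies $C_t$, so all
its encodings satisfy $A_t$. As $M_{t-1}\land A_t$ implies $M_t$, the induction
step follows. But $M_\tau$ is identically false and cannot be secured, a
contradiction.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:locality}]
For a set $S$ of terms of $M$, let $\mathcal N(S)$ be the set of components of
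$\Gamma$ in which some term of $S$ has a literal. Choose $S$ inclusion-maximal
subject to $|\mathcal N(S)|\le2|S|$, which the empty set satisfies. By maximality,
every nonempty set $S'$ of terms outside $S$ has
$|\mathcal N(S')\setminus\mathcal N(S)|>2|S'|$. By Hall's theorem we can therefore
choose two literals $\lambda_u,\lambda'_u$ in each term $u\notin S$ so that all
chosen literals lie in distinct components outside $\mathcal N(S)$.

Let $B$ be the set of blocks in the components of $\mathcal N(S)$. Then
$|B|\le4|S|\le4s$. Let $\Gamma'$ consist of the clauses of $\Gamma$ within $B$ and
the clauses $\overline{\lambda_u}\lor\overline{\lambda'_u}$ for $u\notin S$. This is
a frame.

Let $\xi$ and $\xi'$ be as in the claim, and let $\alpha'$ be an encoding of $\xi'$
that satisfies $\Gamma'$. We define an encoding $\alpha$ of $\xi$ that satisfies
$\Gamma$. On $B$, let $\alpha$ agree with $\alpha'$. On the component of each
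$\lambda_u$, use $(\ast)$ to falsify $\lambda_u$. On the remaining components, use
any encoding of $\xi$ that satisfies $\Gamma$. The terms in $S$ lie within $B$, so
they have the same values under $\alpha$ and $\alpha'$. All other terms are false
under both assignments. Since $\alpha$ satisfies $M$, so does $\alpha'$.
\end{proof}

\section{Simulating Computation in Space Six}\label{sec:simulation}

Fix a monotone system $(\Phi,X_0,z)$ of size $m$ with hitting time $T$, and fix
$L\ge1$. Let $\mathrm{in}_i$ and $\mathrm{out}_i$ denote the $i$th input and output
wires of $\Phi$. We construct a Horn formula $H$ and take $F=H\sel$.

There are four \emph{phases} $\star,0,1,2$, with
\[
  \nxt(\star)=0,\qquad \nxt(0)=1,\qquad \nxt(1)=2,\qquad \nxt(2)=0 .
\]
We use that $\star$ is not a value of $\nxt$, and that $\nxt(\nxt(a))\ne a$ for
all $a$. Consider the tree whose nodes are the words of length at most $L$ over
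the four phases. The children of $\nu$ are the words $\nu a$. The \emph{height} of
a node is $L$ minus its length, and a leaf counts as lying below itself.

Each inner node runs the system by passing its state from child to child. A child
may use the state it has received only after completing a run of its own. To
express this we introduce \emph{facts}, each with a \emph{home} node.
\begin{itemize}
\item Every node $\mu$ is the home of a fact $d_\mu$, meaning that $\mu$ is done.
\item Every node $\mu$ other than the root is the home of facts $r_{\mu,i}$ for
  $i\in[k]$, which hold the state received, and facts $g_{\mu,w}$ for the wires $w$
  of $\Phi$.
\end{itemize}
The formula $H$ has a variable $f@p$ for every fact $f$ and every leaf $p$ below
the home of $f$. The blocks are the leaves, and block $p$ consists of all
variables $f@p$.

The following clauses are included within every block that has copies of all the
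facts involved. Here $\mu=\nu a$ ranges over the nodes other than the root.
\begin{enumerate}
\item[(H1)] $d_p$, for each leaf $p$.
\item[(H2)] $r_{\mu,i}$, if $a=\star$ and $i\in X_0$.
\item[(H3)] $r_{\mu,i}\land d_\mu\to g_{\mu,\mathrm{in}_i}$, for $i\in[k]$.
\item[(H4)] $g_{\mu,u}\land g_{\mu,v}\to g_{\mu,w}$ for each gate $w=u\land v$, and
  both $g_{\mu,u}\to g_{\mu,w}$ and $g_{\mu,v}\to g_{\mu,w}$ for each gate
  $w=u\lor v$.
\item[(H5)] $g_{\mu,\mathrm{in}_z}\to d_\nu$.
\item[(H6)] $\overline{d_{\mathrm{root}}}$.
\end{enumerate}
Two further kinds of clauses connect different blocks.
\begin{enumerate}
\item[(H7)] $f@p\to f@q$, for every fact $f$ and all distinct leaves $p,q$ below its
  home.
\item[(H8)] $g_{\mu,\mathrm{out}_i}@p\to r_{\mu',i}@q$, for $i\in[k]$, $\mu=\nu a$,
  $\mu'=\nu\,\nxt(a)$, and all leaves $p$ below $\mu$ and $q$ below $\mu'$.
\end{enumerate}

Clauses within a block have at most three literals, and clauses between blocks
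have two. Hence $F=H\sel$ is a 4-CNF formula. There are $4^L$ blocks with $O(Lm)$
variables each, so the size $N$ of $F$ satisfies $m\le N=O(16^LLm)$. The formula
can clearly be written down in time polynomial in $m$ and $2^L$.

For a set $Y$ of facts, we abbreviate the position $(p,\{f@p:f\in Y\})$ by $(p,Y)$.

\begin{lemma}\label{lem:upper}
Suppose that $T<\infty$. Let $\nu$ be a node, $p$ a leaf below $\nu$, and $Y$ a set
of facts whose homes are $\nu$ or ancestors of $\nu$. Then a sequence of steps
leads from $(p,Y)$ to $(p,Y\cup\{d_\nu\})$.
\end{lemma}

\begin{proof}
We use induction on the height of $\nu$. For a leaf, (H1) gives the step.

For an inner node, put $a_0=\star$ and $a_{j+1}=\nxt(a_j)$. Let $\mu_j=\nu a_j$, let
$p_j$ be a leaf below $\mu_j$, and let $Y_j=Y\cup\{r_{\mu_j,i}:i\in X_j\}$. By (H7)
and (H2) there is a step from $(p,Y)$ to $(p_0,Y_0)$. From $(p_j,Y_j)$, the
induction hypothesis for $\mu_j$ leads to $(p_j,Y_j\cup\{d_{\mu_j}\})$. If $j<T$,
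then (H3), (H4), (H8) and (H7) give a step from there to $(p_{j+1},Y_{j+1})$. If
$j=T$, then $z\in X_j$, and (H3), (H5) and (H7) give a step to
$(p,Y\cup\{d_\nu\})$.
\end{proof}

The next lemma says that with at most $L$ blocks at a time there is no shortcut.

\begin{lemma}\label{lem:lower}
Every schedule of width $L$ and length $\tau\le T$ has a solution.
\end{lemma}

\begin{proof}
Let $P_1,\dots,P_\tau$ be the schedule. The \emph{load} of a node $\mu$ at time $t$
is the number of leaves below $\mu$ that belong to $P_t$. A \emph{visit} of $\mu$ is
a maximal interval of times during which its load is positive. Every visit of a
child lies within a visit of its parent.

We will give each fact one truth value on each visit of its home. This determines
$\xi_t$ as follows. For $p\in P_t$, the variable $f@p$ gets the value of $f$ on the
visit containing $t$, and all other variables are false. For any choice of values,
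$\xi_t$ and $\xi_{t+1}$ agree on $P_t\cap P_{t+1}$, and the clauses (H7) within
$P_t$ hold.

The clauses (H1)--(H5) and (H8) are definite Horn clauses. So there is a least
choice of values under which each $\xi_t$ satisfies those of them that lie within
$P_t$, and we take this choice. Call a visit of $\mu$ \emph{successful} if $d_\mu$ is
true on it. To verify (H6) we have to show that no visit of the root is
successful. The root has height $L$ and load at most $L$, so this follows from the
next claim.
\end{proof}

\begin{claim}\label{claim:load}
During a successful visit of a node $\nu$ of height $h$, the load of $\nu$ is at
some time at least $h+1$.
\end{claim}

\begin{proof}
We use induction on $h$. The case $h=0$ holds by the definition of a visit. Let
$h\ge1$, and let $I$ be a visit of $\nu$ during which the load of $\nu$ is at most
$h$. We show that $I$ is not successful.

Consider the visits of children of $\nu$ within $I$. On an unsuccessful one, all
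$g$-facts of that child are false, by minimality and because $\Phi$ has no
constants. Such a visit contributes nothing through (H5) or (H8).

By the induction hypothesis, each successful visit of a child contains a time at
which that child has load $h$. All its siblings then have load $0$, so this time
belongs to no other visit of a child of $\nu$. Fix such a \emph{private time} for
each successful visit, and list these visits as $J_1,\dots,J_e$ in the order of
their private times. Then $e\le\tau\le T$. Furthermore,
\begin{equation}\label{eq:path}
  J_i\cap J_j=\emptyset\qquad\text{whenever } j\ge i+2,
\end{equation}
because $J_i$ ends before the private time of $J_{i+1}$ and $J_j$ begins after it.

The \emph{phase} of a visit of $\nu a$ is $a$. For successful visits, draw an arrow
$J\to J'$ if $J$ and $J'$ intersect and the phase of $J'$ is $\nxt$ of the phase of
$J$. For a successful visit $J$ of a child $\mu$, let $X(J)$ be the set of $i$ such
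that $g_{\mu,\mathrm{in}_i}$ is true on $J$. By minimality, the true output wires on
$J$ are given by $\Phi(X(J))$, and
\begin{equation}\label{eq:flow}
  X(J')=\begin{cases}
    X_0 & \text{if $J'$ has phase $\star$,}\\
    \bigcup_{J\to J'}\Phi(X(J)) & \text{otherwise.}
  \end{cases}
\end{equation}

By~\eqref{eq:path}, arrows only join neighbours in the list. No two visits have
arrows in both directions, and no arrow enters a visit of phase $\star$. It follows
that a visit with an outgoing arrow has at most one incoming arrow, which comes
from its other neighbour.

Now take an arrow $J\to J'$ and follow incoming arrows backwards from $J$. This
path never branches and moves in one direction along the list. It ends at a visit
with no incoming arrow, whose set is $X_0$ or $\emptyset$ by~\eqref{eq:flow}. Hence
$\Phi(X(J))$ is either empty or equal to $X_j$ for some $j\le e-1$. So every set
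$X(J')$ is a union of sets $X_j$ with $j\le e-1<T$, and none of these contains $z$.
The premise of (H5) is therefore false on all visits of children within $I$. By
minimality, $d_\nu$ is false on $I$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:simulation}]
Suppose that $T<\infty$. Lemma~\ref{lem:upper} for the root gives steps from
$(p,\emptyset)$ to $(p,\{d_{\mathrm{root}}\})$. By (H6) and Lemma~\ref{lem:six}, $F$
has a refutation in space $6$.

In particular, forward chaining refutes $H$, and it can do so while deriving each
variable only once. Whenever it derives a variable $x$ of a block $p$, we derive
the two clauses $[y_p\ne b]\lor x^b$ from the corresponding clauses for the
premises and the axioms arising from the clause used. Each such derivation, and
the final contradiction with (H6), involves only constantly many variables. This
gives a refutation in length $O(N)$ and width $O(1)$.

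Finally, suppose that $F$ has a term refutation in space $s$ and length $\tau$,
where $8s+2\le L$. By Lemma~\ref{lem:lifting}, some schedule of width $L$ and
length $\tau$ has no solution. By Lemma~\ref{lem:lower}, $\tau>T$.
\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

We have located a threshold for formulas refutable in constant space. Below a
logarithmic space bound their refutations can be exponentially long and
\PSPACE-hard to detect. Above a polylogarithmic bound they always have
quasi-polynomial tree-like refutations, which can be found in quasi-polynomial
time.

We have not determined the exact position of the threshold. For space $6$ it lies
between $\Omega(\log N)$ and $O(\log^7N)$, and it would be interesting to know
whether the exponent has to grow with $s$ as it does in
Theorem~\ref{thm:speedup}. That theorem gives nothing once $s$ exceeds $\log n$,
so it settles the comparison of space with tree-like length raised in~\cite{PR23}
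only for constant space.

Our hardness results start at space $6$. Space $3$ amounts to input resolution,
which is decided by unit propagation. We do not know the complexity of deciding
space $4$ or $5$.

Finally, we have shown that constant monomial space implies polylogarithmic clause
space. Does it imply constant clause space, in the way that it implies constant
width for formulas of bounded width~\cite{GKT19}?

\appendix
\section{Appendix}\label{app:standard}

For completeness we prove the two standard facts stated in
Section~\ref{sec:prelims}.

\begin{proof}[Proof of Observation~\ref{obs:tree}]
For each node of the tree we derive a clause that is falsified by the answers
leading to it. At a leaf this is an axiom. At an inner node we first derive the
clause for the answer ``true'' and keep it while deriving the clause for the answer
``false''. We then resolve the two, or keep one of them if it does not mention the
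queried variable. The subtree for ``false'' has cost at most $R-1$, so induction
gives space at most $R+2$. A path has at most $n$ queries and is determined by the
positions of its at most $R$ answers ``false''. Hence there are at most $(n+1)^R$
leaves.

To find a tree of cost $R$ under a partial assignment $\alpha$, proceed as follows.
If $\alpha$ falsifies an axiom, stop. Otherwise, fail if $R=0$. If $R>0$, search
recursively for an unassigned literal $\lambda$ such that there is a tree of cost
$R-1$ under $\alpha$ extended by $\lambda=0$, and fail if there is none. Then extend
$\alpha$ by $\lambda=1$ and repeat. If a tree of cost $R$ exists, its first query is
a suitable $\lambda$. Extending $\alpha$ never increases the cost needed, so any
suitable $\lambda$ will do. Each call makes at most $2n^2$ recursive calls with
parameter $R-1$, which gives the time bound.
\end{proof}

\begin{proof}[Proof of Observation~\ref{obs:depth}]
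Delete all steps that add a clause already in memory, and then all steps on which
the empty clause does not depend. For every remaining clause except the last, keep
one edge to a clause inferred from it. This yields a tree of depth at most $d$ that
spans the refutation and in which every node has at most two children. A node is
\emph{waiting} from the time it is derived until its parent is derived, and it is
in memory while it waits.

Define the \emph{rank} of a leaf to be $1$. The rank of an inner node is the largest
rank of a child, plus $1$ if there are two children of equal rank. A subtree of rank
$h$ has $h$ waiting nodes at some moment. To see this by induction, consider two
sibling subtrees of equal rank and the later of their two moments. At that moment
the other subtree has been started, so it also has a waiting node. Hence the root
has rank at most $s$.

A tree of rank $h$ and depth $d$ has at most $(d+1)^h$ nodes. For $h=1$ it is a
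path. For $h\ge2$, follow children of largest rank from the root. This path has at
most $d+1$ nodes, and at most $d$ subtrees hang off it, each of rank at most $h-1$
and depth at most $d-1$. By induction, the total is at most
$d+1+d^h\le(d+1)^h$.
\end{proof}

\end{document}
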